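\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[textwidth=15.5cm,textheight=23cm,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}{Theorem}
\newtheorem{maincorollary}[mainresult]{Corollary}
\newcommand{\Hf}{\mathcal H_f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gn}{gn}
\DeclareMathOperator{\rk}{rank}
\setlist[enumerate]{label=(\arabic*),leftmargin=2em,itemsep=2pt}

\title[A graph with transcendental broadcast rate]{Lattice walks and a graph with transcendental broadcast rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 94A17. Secondary 05C50, 05C57, 11J89}
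\keywords{Index coding, broadcast rate, guessing number, fractional Haemers bound, information inequality, transcendence}

\begin{document}

\begin{abstract}
We construct a finite undirected graph whose broadcast rate in index coding
is transcendental. The rate is computed exactly in terms of a complete
elliptic integral. The guessing number of the graph is also transcendental,
and so is its fractional Haemers bound over every field. We first prove a
linear information inequality whose best constant is a sum over walks in
the plane. We then encode this constant in a graph by means of
orthogonality relations.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finite simple graph with vertex set $V$, and let $\Sigma$ be a finite alphabet with at least two letters. An index code is a map $M:\Sigma^V\to\mathcal M$ such that each coordinate $x_v$ is determined by $M(x)$ and the coordinates at the neighbors of $v$ \cite{BK,BBJK}. Its rate is $\log|\mathcal M|/\log|\Sigma|$. The infimum of the rates over all alphabets and codes is the broadcast rate $\beta(G)$ \cite{AHLSW}. It need not be an integer, since the pentagon has $\beta=5/2$ \cite{BKL}. To our knowledge, all values determined so far are rational, and it has been open whether an irrational value occurs, even for directed graphs. In this paper we show that the broadcast rate of an undirected graph can be transcendental.

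The codes that we construct are linear. For a field $F$, consider the matrices over $F$ made of $d\times d$ blocks indexed by $V\times V$, with identity blocks on the diagonal and zero blocks at distinct nonadjacent pairs. The infimum of $\rk/d$ over all $d$ and all such matrices is the fractional Haemers bound $\Hf(G;F)$ \cite{Blasiak,BC}. For finite $F$ it is the best rate approached by linear index codes over $F$. Put
\begin{equation}\label{eq:theta}
 \theta=\frac73-\frac1{\sqrt5}+\frac15\sum_{n\ge0}\binom{2n}{n}^{2}25^{-n}=2.140\ldots
\end{equation}

\begin{mainresult}\label{main}
There are a finite undirected graph $G$, a rational number $a$ and a positive integer $q$ such that
\[
 \beta(G)=\Hf(G;F)=a-\frac{\theta}{q}\qquad\text{for every field }F .
\]
This number is transcendental. For another choice of $G,a,q$, the same formula holds with the quadratic irrational $2-1/\sqrt5$ in place of $\theta$.
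\end{mainresult}

Riis introduced the guessing number $\gn(G)$, also called the entropy or storage capacity of $G$ \cite{Riis,Maz}. It is the supremum of $\log|\mathcal C|/\log|\Sigma|$ over all sets $\mathcal C\subseteq\Sigma^V$ on which each coordinate is a function of the neighboring coordinates. Christofides and Markstr\"om conjectured that it is given by a fractional clique cover \cite{CM}, which would make it rational. Baber, Christofides, Dang, Riis and Vaughan disproved that formula \cite{BCDRV}. Gadouleau showed that only finitely many guessing numbers of undirected graphs lie in any bounded interval \cite{Gad}. For the fractional Haemers bound, Bukh and Cox left open whether the infimum is attained \cite{BC}.

\begin{maincorollary}\label{main:cor}
There is a finite undirected graph with transcendental guessing number for which the infimum defining $\Hf(G;F)$ is not attained over any field.
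\end{maincorollary}

A lower bound for $\beta$ must apply to nonlinear codes, and we obtain ours from an inequality for Shannon entropy. Zhang and Yeung found the first such inequality that does not follow from monotonicity and submodularity \cite{ZY}. Their method is to adjoin a conditionally independent copy of some of the variables. Mat\'u\v s iterated it to obtain infinitely many independent inequalities \cite{Matus}. We use an arbitrarily long chain of copies and determine the best constant in the limiting inequality. All random variables below take finitely many values.

\begin{mainresult}\label{main:ineq}
There are a finite set $N$, a subset $Y\subseteq N$, an element $Z\in N$ and an integer linear combination $\Delta$ of joint entropies such that
\[
 H(Y)\le\theta H(Z)+\Delta
\]
for all random variables indexed by $N$. The constant $\theta$ cannot be lowered.
\end{mainresult}

Section~\ref{sec:ineq} proves this by reading three variables at three times along the chain. Their joint entropy satisfies a recursive inequality in the two time differences. One difference leads to central binomial coefficients, and two lead to their squares. The series of these squares, evaluated at another point, was used by Monsky \cite{Monsky} and Truong \cite[Section~6]{Truong} in their work on transcendental Hilbert--Kunz multiplicities. We deduce transcendence from Schneider's theorem as they do.

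Conditions on entropies can be encoded in networks \cite{CG}, and networks can be encoded in index coding problems \cite{EEL}. Systems of such conditions can also express undecidable problems \cite{Li,KY,Yashfe}. These results concern the feasibility of prescribed rates or constraints. To compute an optimal rate, one must also rule out codes that gain by violating the conditions slightly. This requires an error term that is linear in the violations, which a conditional information inequality need not have \cite{KR}. Theorem~\ref{main:ineq} is unconditional, and the next theorem transfers any such inequality to a graph.

By an \emph{entropy function} on $N$ we mean a positive multiple of $S\mapsto H(X_S\mid X_*)$, for random variables $(X_i)_{i\in N}$ and $X_*$. By a \emph{rank function} over $F$ we mean $S\mapsto\dim\sum_{i\in S}X_i$, for subspaces $X_i$ of a finite-dimensional vector space over $F$.

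\begin{mainresult}\label{main:transfer}
Let $(w_i)_{i\in N}$ be positive integers, and let $\Lambda(h)$ be an integer linear combination of the values $h(S)$, $S\subseteq N$. There are a finite undirected graph $G$, a rational number $a$ and a positive integer $q$ with the following properties.
\begin{enumerate}
\item If $\Lambda(h)\ge\mu$ for every entropy function with $h(i)\le w_i$ for all $i$, then $\beta(G)\ge a+\mu/q$.
\item If $\rho$ is a rank function over $F$ and $d$ is a positive integer with $\rho(i)\le w_id$ for all $i$, then $\Hf(G;F)\le a+\Lambda(\rho)/(qd)$.
\end{enumerate}
\end{mainresult}

Section~\ref{sec:dep} expresses $\Lambda$ through functional dependencies. Section~\ref{sec:graph} tests each dependency with an undirected graph, using an indefinite bilinear form for the linear codes. It then divides the contribution of $\Lambda$ by $q$, so that a violation costs at least as much as it gains. Section~\ref{sec:proof} deduces Theorem~\ref{main} and Corollary~\ref{main:cor}. The construction is effective, but the graphs are very large.

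We use the usual notation for any polymatroid $h$, that is, any monotone submodular function with $h(\varnothing)=0$. Commas denote unions, $h(A\mid B)=h(A,B)-h(B)$, and $I(A;B\mid C)=h(A\mid C)-h(A\mid B,C)$.

\section{An information inequality from walks in the plane}\label{sec:ineq}

\subsection{The sum over walks}

Let $J\subset\mathbb Z^3$ consist of the four vectors $j=(j_0,j_1,j_2)=(0,\pm1,\pm1)$. A walk of length $n$ is a word $\omega\in J^n$, and $p(\omega)$ is the sum of its letters. Throughout this section $\kappa$ is either $\{0,1,2\}$ or $\{1,2\}$. Let $s(p)$ be the number of distinct values among the $p_k$ with $k\in\kappa$, and put
\[
 \theta_\kappa=\sum_{n\ge0}5^{-n-1}\sum_{\omega\in J^n}s(p(\omega)).
\]
Since $s\le3$, we have $\theta_\kappa\le3$.

\begin{lemma}\label{lem:walks}
One has $\theta_{\{1,2\}}=2-1/\sqrt5$ and $\theta_{\{0,1,2\}}=\theta$. The number $\theta$ is transcendental.
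\end{lemma}
\begin{proof}
In the two cases, $s(p)$ equals respectively
\[
 2-\mathbf 1_{p_1=p_2},\qquad
 3-\mathbf 1_{p_1=0}-\mathbf 1_{p_2=0}-\mathbf 1_{p_1=p_2}+\mathbf 1_{p_1=p_2=0}.
\]
Give a walk of length $n$ the weight $5^{-n}$. The total weight is $5$. The number of walks of length $n$ with $p_1=p_2$ is the constant term of $(t+2+t^{-1})^n$, which is $\binom{2n}{n}$. These walks have total weight $\sqrt5$. A walk with $p_1=0$ has even length $2n$, and there are $4^n\binom{2n}{n}$ of them. Their total weight is $5/3$, and the same holds for $p_2=0$. The closed walks have total weight
\[
 T=\sum_{n\ge0}\binom{2n}{n}^{2}25^{-n}
  =\frac2\pi\int_0^1\frac{dx}{\sqrt{(1-x^2)(1-\frac{16}{25}x^2)}}.
\]
This gives both values.

Schneider's theorem states that a nonzero period of a holomorphic differential on an elliptic curve, both defined over $\overline{\mathbb Q}$, is a transcendental multiple of $\pi$ \cite{Schneider}. It applies to the period $2\pi T$ of $dx/y$ on $y^2=(1-x^2)(1-\frac{16}{25}x^2)$. Hence $T$ and $\theta$ are transcendental.
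\end{proof}

\subsection{The error terms}\label{sec:terms}

Let $W$ be the tuple of variables
\[
 P_i^k,\ P_i^*,\ Q_j^k,\ Q_j^*,\ R_j^k,\ C_{ij},\ C,\ Z
 \qquad(1\le i\le5,\ j\in J,\ 0\le k\le2).
\]
The set $N$ indexes $W$, a second tuple $W'$ of the same shape, and three further variables $K,K',D$. Write $P_i=(P_i^0,P_i^1,P_i^2,P_i^*)$ and define $Q_j$ in the same way. Let $Y=(Q_j^k)_{k\in\kappa}$ for one fixed $j\in J$.

We think of $W$ and $W'$ as two consecutive states of a process. The terms below measure the failure of three conditions. The five processes $P_i$ should be independent. Each $Q_j$ should be recoverable from each $P_i$ with the help of a one-time pad $C_{ij}$. Finally, with the pad $C$, the $P_i$ should be recoverable from $Z$ and shifted versions $R_j$ of the four $Q_j$.

A \emph{family} is one of the lists $(P_1,\ldots,P_5,C)$ and $(Q_j,C_{ij})$. For a family $\mathcal A$, let $\mathbf A$ be the union of its members. Consider the following terms, for all families and all $i,j,k$.
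\begin{gather}
 I(K;W),\qquad I(K;W'),\label{term:key}\\
 \sum_{A\in\mathcal A}H(A)-H(\mathbf A),\qquad
 \sum_{A\in\mathcal A}H(A'\mid A,K)-H(\mathbf A'\mid W,K),\label{term:ind}\\
 H(Q_j^k\mid P_i^k,C_{ij}),\qquad
 H\bigl(P_i^k\mid (R_j^k)_{j\in J},Z,C\bigr),\label{term:pad}\\
 \begin{cases}
 H(R_j^k\mid Q_j^k)&\text{if }j_k=0,\\
 H(R_j^k\mid (Q_j^k)',K)&\text{if }j_k=1,\\
 H((R_j^k)'\mid Q_j^k,K)&\text{if }j_k=-1.
 \end{cases}\label{term:shift}
\end{gather}
Let $\eps$ be the sum of these terms, of the terms obtained from them by replacing $(W,W',K)$ with $(W',W,K')$, and of $H(Z'\mid Z,D)$ and $I(Z';D)$. Every term is nonnegative, so every term is at most $\eps$. The last two give
\begin{equation}\label{eq:seed}
 H(Z')=H(Z'\mid D)+I(Z';D)\le H(Z)+\eps .
\end{equation}

\subsection{The recursion along a Markov chain}

Fix random variables indexed by $N$. Construct a chain $(W_t,K_t)_{t\in\mathbb Z}$ in which $(W_t,W_{t+1},K_t)$ has the law of $(W,W',K)$ for even $t$ and the law of $(W',W,K')$ for odd $t$. Consecutive triples have the same marginal on their common entry, and we glue them conditionally independently. Thus $(W_u,K_u)_{u<t}$ and $(K_u,W_{u+1})_{u\ge t}$ are independent given $W_t$.

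For a subtuple $A$ of $W$, write $A_t$ for the corresponding part of $W_t$, and put $A_{[n]}=(A_t)_{|t|\le n}$. Let $H_n$ denote entropy conditioned on $\mathcal K_n=(K_t)_{-n\le t<n}$.

\begin{lemma}\label{lem:chain}
Let $n\ge0$.
\begin{enumerate}
\item If $X$ is a function of $W_{[n]}$, then $H_n(X)\le H_{n+1}(X)+2\eps$.
\item Let $\mathcal A$ be a family, and let $X_A$ be a function of $A_{[n]}$ for each $A\in\mathcal A$. Then
\[
 \sum_{A\in\mathcal A}H_n(X_A)-H_n\bigl((X_A)_{A\in\mathcal A}\bigr)\le(4n+1)\eps .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The difference $H_n(X)-H_{n+1}(X)$ is at most
\[
 I(K_n;W_{[n]},\mathcal K_n)+I(K_{-n-1};W_{[n]},\mathcal K_n,K_n).
\]
By the Markov property this equals $I(K_n;W_n)+I(K_{-n-1};W_{-n})$. Now (1) follows from \eqref{term:key}.

The left side of (2) is the sum of the conditional mutual informations between each $X_A$ and its predecessors in the list. By data processing we may therefore take $X_A=A_{[n]}$. With sums over $-n\le t<n$, the chain rule gives
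\[
 H_n(A_{[n]})\le H(A_{-n})+\sum_tH(A_{t+1}\mid A_t,K_t).
\]
For the union, apply the chain rule in order of time and add $W_t$ to the condition at step $t$. The Markov property gives
\[
 H(\mathbf A_{[n]},\mathcal K_n)\ge H(\mathbf A_{-n})+\sum_tH(K_t,\mathbf A_{t+1}\mid W_t).
\]
Since $H(\mathcal K_n)\le\sum_tH(K_t)$, it follows that
\[
 H_n(\mathbf A_{[n]})\ge H(\mathbf A_{-n})
 +\sum_t\bigl(H(\mathbf A_{t+1}\mid W_t,K_t)-I(K_t;W_t)\bigr).
\]
Compare the two bounds using \eqref{term:key} and \eqref{term:ind}. The initial time contributes at most $\eps$, and each of the $2n$ steps contributes at most $2\eps$.
\end{proof}

\begin{proposition}\label{prop:upper}
All random variables indexed by $N$ satisfy $H(Y)\le\theta_\kappa H(Z)+181\eps$.
\end{proposition}
\begin{proof}
For $p\in\mathbb Z^3$, let $Q_j[p]$ be the tuple obtained by reading $Q_j^k$ at time $p_k$, for each $k\in\kappa$. Define $P_i[p]$ and $R_j[p]$ in the same way, and put $Z[p]=(Z_{p_k})_{k\in\kappa}$. By \eqref{eq:seed},
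\[
 H(Z[p])\le s(p)z,\qquad z=H(Z)+\eps .
\]
For $\max_k|p_k|\le n$, set $f_n(p)=\max_{j\in J}H_n(Q_j[p])$. We claim that
\begin{equation}\label{eq:recursion}
 5f_n(p)\le\sum_{j\in J}f_{n+1}(p+j)+s(p)z+(24n+82)\eps .
\end{equation}

Put $m=n+1$ and $\delta=(4m+1)\eps$. Apply Lemma~\ref{lem:chain}(1), then Lemma~\ref{lem:chain}(2) for the family $(Q_j,C_{ij})$, and then the first term of \eqref{term:pad} at the times $p_k$. For all $i$ and $j$ this gives
\[
 H_n(Q_j[p])\le H_m\bigl(Q_j[p]\mid (C_{ij})_{[m]}\bigr)+2\eps+\delta
 \le H_m(P_i[p])+5\eps+\delta .
\]
Hence $5f_n(p)\le\sum_iH_m(P_i[p])+25\eps+5\delta$. Next use the family $(P_1,\ldots,P_5,C)$ and the second term of \eqref{term:pad}. We obtain
\begin{align*}
 \sum_iH_m(P_i[p])&\le H_m\bigl((P_i[p])_i\mid C_{[m]}\bigr)+\delta\\
 &\le\sum_{j\in J}H_m(R_j[p])+s(p)z+15\eps+\delta .
\end{align*}
The times $p_k$ and $p_k+j_k$ lie in $[-m,m]$, so \eqref{term:shift} gives $H_m(R_j[p])\le H_m(Q_j[p+j])+3\eps$. The errors add up to $52\eps+6\delta=(24n+82)\eps$. This proves \eqref{eq:recursion}.

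Iterate \eqref{eq:recursion} from $n=0$ and $p=0$. The values $f_n(p)$ are bounded by $3H(W,W')$, so the remainder after $n$ steps is $O((4/5)^n)$. Therefore
\[
 H(Y)\le f_0(0)\le\theta_\kappa z+\frac{\eps}5\sum_{n\ge0}\Bigl(\frac45\Bigr)^n(24n+82)
 =\theta_\kappa z+178\eps .
\]
The assertion follows because $\theta_\kappa\le3$.
\end{proof}

\subsection{Linear models}

The expression $\eps$ makes sense for any set function on $N$. We now find rank functions on which it vanishes.

\begin{proposition}\label{prop:model}
Let $F$ be a field, let $\nu\ge1$ and put $d=5^\nu$. There is a rank function $\rho$ on $N$ over $F$ such that $\eps(\rho)=0$, $\rho(Z)=d$, every element of $N$ has rank at most $100d$, and
\[
 \frac{\rho(Y)}d=\sum_{n<\nu}5^{-n-1}\sum_{\omega\in J^n}s(p(\omega)).
\]
\end{proposition}
\begin{proof}
We assign disjoint sets of \emph{registers} to the $P_i$, the $Q_j$ and $Z$. For every walk $\omega$ of length $n<\nu$, each $P_i$ and each $Q_j$ receives $5^{\nu-1-n}$ registers with label $\omega$ and radius $n+1$. The variable $Z$ receives $d$ registers of radius zero. Write $r_\lambda$ for the radius of a register $\lambda$. The ambient space has a basis consisting of vectors $\xi_\lambda(u)$ and $\xi'_\lambda(u)$, for all $\lambda$ and all integers $|u|\le r_\lambda$. The number of unprimed vectors is at most
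\[
 d+9\cdot\frac d5\sum_{n\ge0}\Bigl(\frac45\Bigr)^n(2n+3)=100d .
\]

The five $P_i$ together have as many registers with a label $\omega j$ of length less than $\nu$ as $Q_j$ has with label $\omega$. They have $d$ registers with the empty label. We can therefore choose an injection $\sigma$ on the registers of the $P_i$ that sends those with label $\omega j$ to registers of $Q_j$ with label $\omega$, and those with the empty label to registers of $Z$. In both cases $r_{\sigma\lambda}=r_\lambda-1$.

Let $P_i^*$, $Q_j^*$ and $Z$ be spanned by all unprimed vectors of their registers. Let $P_i^k$ and $Q_j^k$ be spanned by the vectors $\xi_\lambda(p_k(\omega))$, where $\lambda$ runs through the registers of $P_i$ or $Q_j$ and $\omega$ is the label of $\lambda$. Let $R_j^k$ be spanned by the vectors $\xi_\lambda(p_k(\omega)+j_k)$ for the registers of $Q_j$. To define $C_{ij}$, pair each register $\lambda$ of $P_i$ bijectively with a register $\tilde\lambda$ of $Q_j$ with the same label. Then put
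\[
 C_{ij}=\langle\xi_\lambda(u)-\xi_{\tilde\lambda}(u):|u|\le r_\lambda\rangle,\qquad
 C=\langle\xi_\lambda(u)-\xi_{\sigma\lambda}(u):|u|\le r_{\sigma\lambda}\rangle ,
\]
where for $C$ we use the registers of all five $P_i$. Define $W'$ by the same formulas with primed vectors. Finally put
\[
 K=\langle\xi'_\lambda(u)-\xi_\lambda(u+1):\text{all }\lambda,\ -r_\lambda\le u<r_\lambda\rangle ,
\]
define $K'$ by exchanging primed and unprimed vectors, and let $D$ be spanned by the vectors $\xi_\lambda(0)-\xi'_\lambda(0)$ for the registers of $Z$. The assertions about ranks are immediate, and it remains to show that $\eps(\rho)=0$.

The space $K$ meets the spans of $W$ and $W'$ trivially, so the terms \eqref{term:key} vanish. The terms \eqref{term:shift}, the first terms of \eqref{term:pad}, and the two terms involving $D$ vanish by definition. If $\lambda$ is a register of $P_i$ with label $\omega$, then $|p_k(\omega)|\le r_{\sigma\lambda}$. Moreover $\xi_{\sigma\lambda}(p_k(\omega))$ lies in $R_j^k$ when $\omega$ ends in $j$, and in $Z$ when $\omega$ is empty. Thus the second terms of \eqref{term:pad} vanish.

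The members of each family form a direct sum, since $\sigma$ is injective. This treats the first term of \eqref{term:ind}. For the second, each member $A$ has a basis made of strings of vectors indexed by $u$. Modulo $A+K$, the space $A'$ is spanned by the last vector of each string. So it suffices to show that these last vectors, over the whole family, are independent modulo $W+K$. The quotient by $W+K$ has as a basis the vectors $e_\lambda=\xi'_\lambda(r_\lambda)$. For $(Q_j,C_{ij})$ the last vectors are $e_{\tilde\lambda}$ and $e_\lambda-e_{\tilde\lambda}$. For $(P_1,\ldots,P_5,C)$ their classes are $e_\lambda$ and $-e_{\sigma\lambda}$, because $r_{\sigma\lambda}<r_\lambda$. Both lists are independent. The terms for $(W',W,K')$ vanish by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:ineq}]
Take $\kappa=\{0,1,2\}$ and $\Delta=181\eps$. The inequality follows from Proposition~\ref{prop:upper} and Lemma~\ref{lem:walks}. For optimality, apply Proposition~\ref{prop:model} over $\mathbb F_2$ and restrict a uniformly random linear functional to each subspace. The joint entropies of the resulting variables, in bits, are given by $\rho$. They satisfy $\Delta=0$, and $H(Y)/H(Z)\to\theta$ as $\nu\to\infty$.
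\end{proof}

\section{Functional dependencies and duality}\label{sec:dep}

In this section and the next, $N$, $(w_i)$ and $\Lambda$ are arbitrary data as in Theorem~\ref{main:transfer}. We write $w(S)$ for the total weight of a set. Implied constants depend only on these data.

We first express $\Lambda$ through the value of $h$ on a single set. As in \cite{CG}, we use one-time pads to compare the entropies of different variables. Write
\[
 \Lambda(h)=\sum_{j=1}^{m-c}h(S_j)-\sum_{j=m-c+1}^{m}h(S_j),
\]
where sets may be repeated. By adding and subtracting a term we may assume $c\ge1$. Put $L=w(N)$. Let $V_0$ consist of $N$ and of new elements $U$ and $U_j,M_j,T_j$ for $1\le j\le m$, each of weight $L$. Set $(A_j,B_j)=(S_j,\varnothing)$ for $j\le m-c$, and $(A_j,B_j)=(\{U\},S_j)$ otherwise.

A \emph{dependency} $B\to v$ is a pair with $v\in V_0$ and $B\subseteq V_0\setminus\{v\}$. Let $\mathcal D$ be the list
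\begin{equation}\label{eq:deps}
\begin{gathered}
 U\to i\quad(i\in N),\qquad \{U,U_j\}\to M_j,\qquad U_j\to T_j,\\
 \{U,M_j\}\to U_j,\qquad B_j\cup\{M_j,T_j\}\to v\quad(v\in A_j).
\end{gathered}
\end{equation}
Every element of $V_0$ is the target of a dependency, since $c\ge1$. Put
\[
 \mathcal T=\{T_1,\ldots,T_m\},\qquad S_0=V_0\setminus\mathcal T,\qquad \tau=(m+1)L,
\]
and define the integers $b=w(V_0)-\tau>0$ and $\gamma=w(S_0)+cL-\tau$.

For a polymatroid $h$ on $V_0$ with $h(v)\le w_v$ for all $v$, its dual is
\[
 h^*(S)=w(S)-h(V_0)+h(V_0\setminus S).
\]
If $B\to v$ is a dependency and $S=V_0\setminus(B\cup\{v\})$, then
\begin{equation}\label{eq:dual}
 h^*(v\mid S)=w_v-h(v\mid B).
\end{equation}
We call $(v,S)$ a \emph{test} when it arises in this way from $\mathcal D$.

\begin{lemma}\label{lem:soft}
Let $h$ be as above and let $\eta\ge0$. Suppose that $h^*(V_0)\le b+\eta$ and that $h^*(v\mid S)\ge w_v-\eta$ for every test. Then $h^*(S_0)\ge\gamma+\Lambda(h)-O(\eta)$.
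\end{lemma}
\begin{proof}
The hypotheses say that $h(V_0)\ge\tau-\eta$ and that $h(v\mid B)\le\eta$ for each dependency. The first row of \eqref{eq:deps} gives
\[
 \tau-\eta\le h(V_0)\le h(U,U_1,\ldots,U_m)+O(\eta)\le\tau+O(\eta).
\]
By subadditivity, the value of $h$ on any $r$ of the elements $U,U_1,\ldots,U_m$ is at least $rL-O(\eta)$. The dependency $\{U,M_j\}\to U_j$ then gives $h(U,M_j)\ge2L-O(\eta)$. Since $h(M_j)\le L$ and $h(U,N)\le L+O(\eta)$, we get $I(M_j;U,N)=O(\eta)$. Hence the last dependencies give
\[
 h(A_j\mid B_j)\le h(A_j\mid B_j,M_j)+O(\eta)\le h(T_j)+O(\eta).
\]
Also $h(U_j\mid T_j)\le L+\eta-h(T_j)$, and therefore
\[
 mL-O(\eta)\le h(U_1,\ldots,U_m)\le h(\mathcal T)+\sum_j\bigl(L+\eta-h(T_j)\bigr).
\]
Combining these bounds with $h(U\mid S_j)\ge h(U)-h(S_j)$ yields
\[
 h(\mathcal T)\ge\sum_jh(A_j\mid B_j)-O(\eta)\ge\Lambda(h)+cL-O(\eta).
\]
Substitute this into $h^*(S_0)=w(S_0)-h(V_0)+h(\mathcal T)$.
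\end{proof}

For subspaces $E_v$ of a vector space, write $E_S=\sum_{v\in S}E_v$.

\begin{lemma}\label{lem:exact}
Let $\rho$ be a rank function on $N$ over $F$ with $\rho(i)\le w_id$ for all $i$. There is a vector space $E$ of dimension $bd$ with subspaces $E_v$ of dimension $w_vd$, for $v\in V_0$, such that $E_v\cap E_S=0$ for every test and $\dim E_{S_0}=\gamma d+\Lambda(\rho)$.
\end{lemma}
\begin{proof}
Place subspaces $X_i$ representing $\rho$ in a space $X_U$ of dimension $Ld$. Let $X$ be the direct sum of $X_U$ and $m$ copies $X_{U_j}$, with isomorphisms $\varphi_j:X_U\to X_{U_j}$. Let $X_{M_j}$ be the graph of $\varphi_j$. Let $X_{T_j}$ be the image under $\varphi_j$ of a complement of $X_{B_j}$ in $X_{A_j}+X_{B_j}$. Then $X_v\subseteq X_B$ for every dependency, $\dim X=\tau d$, and $\dim X_{\mathcal T}=\Lambda(\rho)+cLd$.

Choose surjections $F^{w_vd}\to X_v$ and let $\pi:\bigoplus_vF^{w_vd}\to X$ be their sum. Let $E$ be the dual space of $\ker\pi$, and let $E_v$ be spanned by the coordinate functionals of the summand $v$. The annihilator of $E_S$ is the kernel of $\pi$ on the summands outside $S$. Thus
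\[
 \dim E_S=w(S)d-\dim X+\dim X_{V_0\setminus S}.
\]
This gives the dimensions of $E$ and $E_{S_0}$. For a test it gives $\dim(E_v+E_S)=w_vd+\dim E_S$. Since $\dim E_v\le w_vd$ and every $v$ occurs in a test, the remaining assertions follow.
\end{proof}

\section{From dependencies to undirected graphs}\label{sec:graph}

\subsection{Conflicts and orthogonal models}

We describe a graph by its distinct nonadjacent pairs, which we call \emph{conflicts}. We also allow positive integer weights. A vertex of weight $w$ stands for $w$ pairwise nonadjacent vertices with the same neighbors. Thus every weighted graph below is an ordinary simple graph.

Take an index code for a weighted graph with vertex set $V$. Let the messages $x_v\in\Sigma^{w_v}$ be independent and uniform, and measure entropy in units of $\log|\Sigma|$. Put
\begin{equation}\label{eq:g}
 g(S)=H(M\mid x_{V\setminus S})=w(S)-H(x_V\mid M)+H(x_{V\setminus S}\mid M).
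\end{equation}
The first expression is monotone in $S$ and the second is submodular, so $g$ is a polymatroid. The rate of the code is at least $g(V)$. For $v\notin S$ we have $g(v\mid S)=w_v-H(x_v\mid M,x_{V\setminus(S\cup\{v\})})$. The decoding condition therefore gives
\begin{equation}\label{eq:conflict}
 g(v\mid S)=w_v\qquad\text{if $v$ conflicts with every vertex of $S$.}
\end{equation}

For upper bounds we use orthogonal representations over a field, in the manner of Peeters \cite{Peeters}. An \emph{orthogonal model of scale $d$} is a space $\mathbb E$ with a nondegenerate symmetric bilinear form, together with nondegenerate subspaces $E_v$ of dimension $w_vd$, such that conflicting vertices have orthogonal subspaces. A model over a finite extension of $F$ gives
\begin{equation}\label{eq:gram}
 \Hf(G;F)\le\frac{\dim\mathbb E}{d}.
\end{equation}
To see this, choose a basis of each $E_v$ and form the Gram matrix of all these vectors. Its rank is at most $\dim\mathbb E$, its diagonal blocks are invertible, and its blocks at conflicts vanish. Multiply it by the inverse of its block diagonal. Restriction of scalars to $F$ then multiplies the rank and the block size by the same factor.

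By \emph{padding} we mean adjoining an orthogonal summand with an orthonormal basis.

\begin{lemma}\label{lem:hull}
Let $A$ and $B$ be orthogonal subspaces of a nondegenerate space, with $A\cap B=0$. Then $A$ lies in a nondegenerate subspace of $B^\perp$ of dimension at most $2\dim A$.
\end{lemma}
\begin{proof}
The map $B^\perp\to A^*$ is surjective, since $A\cap B^{\perp\perp}=0$. Write $A=A_0\oplus A_1$, where $A_0$ is the radical of $A$. Choose vectors in $B^\perp$ that are orthogonal to $A_1$ and dual to a basis of $A_0$. Together with a basis of $A$, they have an invertible Gram matrix.
\end{proof}

\subsection{A graph for the tests}

A test $(v,S)$ asks that $v$ be independent of $S$, but it imposes no such condition on the elements of $S$. A conflict acts in both directions, so we have to impose the test indirectly.

Put $\alpha=b+3(b+2L)|\mathcal D|$. Start with the weighted set $V_0$, without conflicts. Add a vertex $o$ of weight $\alpha-b$ that conflicts with all of $V_0$. For each test $(v,S)$ add the following vertices, separately for different tests.
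\begin{enumerate}
\item Add vertices $y_0,y_1,y_2$ of weight $b$, with a conflict between $y_1$ and $y_2$.
\item Add a vertex $\bar y$ of weight $\alpha-b$ that conflicts with $y_0$ and with all of $S$.
\item For each of the three pairs
\begin{equation}\label{eq:pairs}
 (y,\mathcal Y)=(y_1,\{y_0\}),\quad(y_2,\{y_0\}),\quad(y_0,\{y_1,y_2\}),
\end{equation}
add vertices $e$ and $f$ of weights $2L$ and $\alpha-b-2L$. The vertices $y,e,f$ conflict pairwise. In addition, $f$ conflicts with $v$, and $e$ conflicts with all of $\mathcal Y$.
\end{enumerate}
Call the resulting weighted graph $G_1$ and its vertex set $V_1$.

\begin{proposition}\label{prop:sound}
There is a constant $c_*\ge0$ with the following property. Let $g$ come from an index code for a weighted graph that contains $G_1$ as an induced subgraph, and put $\ell=g(V_1)-\alpha$. Then $\ell\ge0$, and
\[
 g(S_0)\ge\gamma+\Lambda(h)-c_*\ell
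\]
for some entropy function $h$ on $N$ with $h(i)\le w_i$ for all $i$.
\end{proposition}
\begin{proof}
Fix a test $(v,S)$. By \eqref{eq:conflict}, $g(y_0,\bar y)=\alpha$, so $\ell\ge0$. The same equation for $o$ and $\bar y$ gives
\begin{equation}\label{eq:contain}
 g(V_0)\le b+\ell,\qquad g(S\mid y_0)\le\ell .
\end{equation}
For a pair in \eqref{eq:pairs} it gives
\[
 g(v,e,y)\le\alpha+\ell-w_f,\qquad g(\mathcal Y,f,y)\le\alpha+\ell-w_e,\qquad g(y,e,f)=\alpha .
\]
Since $g(y)+w_e+w_f=\alpha$, the mutual information for $g$ satisfies
\[
 I(v;\mathcal Y\mid y)\le I(v,e;\mathcal Y,f\mid y)\le2\ell .
\]
The conflict between $y_1$ and $y_2$ gives $I(y_1;y_2)=0$. Using the three pairs in turn, we obtain
\begin{align*}
 2I(v;y_0)&\le I(v;y_1)+I(v;y_2)+4\ell\\
 &\le I(v;y_1,y_2)+4\ell\le I(v;y_0)+6\ell .
\end{align*}
Thus $I(v;y_0)\le6\ell$. Together with \eqref{eq:contain} this gives
\[
 g(v\mid S)\ge g(v\mid y_0)-g(S\mid y_0)\ge w_v-7\ell .
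\]

For $A\subseteq V_0$ put $h(A)=H(x_A\mid M,x_{V\setminus V_0})$. This is an entropy function with $h(v)\le w_v$. By \eqref{eq:g}, its dual is the restriction of $g$ to $V_0$. Apply Lemma~\ref{lem:soft} with $\eta=7\ell$.
\end{proof}

\begin{proposition}\label{prop:complete}
Let $\rho$ and $d$ be as in Lemma~\ref{lem:exact}. Over a finite extension of $F$, the graph $G_1$ has an orthogonal model of scale $d$ and dimension $\alpha d$ in which $E_{S_0}$ is nondegenerate of dimension $\gamma d+\Lambda(\rho)$.
\end{proposition}
\begin{proof}
Start with the spaces of Lemma~\ref{lem:exact}. For each test $(v,S)$, enlarge $E_S$ to a space $E_{y_0}$ of dimension $bd$ by adjoining new independent vectors to the ambient space. We still have $E_v\cap E_{y_0}=0$. Choose a symmetric form that is nondegenerate on the enlarged ambient space, on $E$, on $E_{S_0}$, and on all the $E_v$ and $E_{y_0}$. Each condition is the nonvanishing of a nonzero polynomial in the entries of the form. They can therefore be met together over a finite extension of $F$.

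Fix a test. Adjoin an orthogonal summand consisting of two copies $n_1E_{y_0}$ and $n_2E_{y_0}$ of $E_{y_0}$, with the nondegenerate form
\[
 \langle n_1u,n_1u'\rangle=\langle n_2u,n_2u'\rangle=0,\qquad
 \langle n_1u,n_2u'\rangle=-\langle u,u'\rangle .
\]
For $i=1,2$ put $E_{y_i}=\{u+n_iu:u\in E_{y_0}\}$. Both spaces are isometric to $E_{y_0}$, and they are orthogonal to each other.

For a pair $(y,\mathcal Y)$ in \eqref{eq:pairs}, let $A$ and $B$ be the orthogonal projections of $E_v$ and $E_{\mathcal Y}$ to $E_y^\perp$. For $u\in E_v$, write $\bar u$ for its projection to $E_{y_0}$. Then $u\ne\bar u$ unless $u=0$. If $y=y_i$ with $i=1,2$, the projection of $u$ to $E_y$ is $\bar u+n_i\bar u$, and so
\[
 A=\{u-\bar u-n_i\bar u:u\in E_v\},\qquad B=n_iE_{y_0}.
\]
If $y=y_0$, then
\[
 A=\{u-\bar u:u\in E_v\},\qquad B=n_1E_{y_0}\oplus n_2E_{y_0}.
\]
In each case $A\perp B$ and $A\cap B=0$. Apply Lemma~\ref{lem:hull} inside $E_y^\perp$, and pad the resulting subspace to a space $E_e$ of dimension $2Ld$. Then $E_e$ is orthogonal to $E_y$ and $E_{\mathcal Y}$, and $E_v\subseteq E_y\oplus E_e$.

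Each test has added at most $3(b+2L)d$ dimensions. After treating all tests, pad the ambient space to dimension $\alpha d$. In this final space put
\[
 E_o=E^\perp,\qquad E_{\bar y}=E_{y_0}^\perp,\qquad E_f=(E_y\oplus E_e)^\perp .
\]
These spaces are nondegenerate, have the required dimensions, and satisfy all remaining orthogonality relations.
\end{proof}

\subsection{Averaging the contribution of the inequality}

\begin{proof}[Proof of Theorem~\ref{main:transfer}]
Choose an integer $q\ge\max(\alpha,c_*+1)$. Add to $G_1$ vertices $t_1,\ldots,t_q$ of weight one, which conflict with each other and with all of $S_0$. Add also vertices $r_1,\ldots,r_q$ of weight $q$, where $r_j$ conflicts with $t_j$ and with all of $V_1$. Let $G$ be the resulting graph, and put
\[
 a=q+\alpha+1+\frac{\gamma-\alpha}{q}.
\]

For (1), take an index code for $G$. By \eqref{eq:conflict}, its rate is at least $q+g(V_1)+g(t_j\mid V_1)$ for each $j$. Submodularity and \eqref{eq:conflict} give
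\[
 \sum_jg(t_j\mid V_1)\ge g(V_1,t_1,\ldots,t_q)-g(V_1)\ge g(S_0)+q-g(V_1).
\]
Average over $j$ and apply Proposition~\ref{prop:sound}. The rate is at least
\[
 q+\alpha+\ell+1+\frac{\gamma+\mu-c_*\ell-\alpha-\ell}{q}
 =a+\frac\mu q+\Bigl(1-\frac{c_*+1}{q}\Bigr)\ell\ge a+\frac\mu q .
\]

For (2), let $\mathbb E$ be the orthogonal sum of $q$ copies of the model in Proposition~\ref{prop:complete}. It is a model of $G_1$ of scale $qd$ and dimension $\alpha qd$. Let $O_j$ be the orthogonal complement of $E_{S_0}$ within the $j$th copy. It is nondegenerate of dimension
\[
 k=(\alpha-\gamma)d-\Lambda(\rho),\qquad 0\le k\le\alpha d\le qd .
\]
Pad each $O_j$ to a space $E_{t_j}$ of dimension $qd$, using separate summands. The ambient space now has dimension $\alpha qd+q(qd-k)$. Pad it further to dimension $(\alpha+q+1)qd-k$, and put $E_{r_j}=(\mathbb E+E_{t_j})^\perp$. This space is nondegenerate of dimension $q^2d$. We have obtained a model of $G$ of scale $qd$, and \eqref{eq:gram} gives
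\[
 \Hf(G;F)\le\alpha+q+1-\frac{k}{qd}=a+\frac{\Lambda(\rho)}{qd}.\qedhere
\]
\end{proof}

\section{The invariants of the graph}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first recall that $\beta(G)\le\Hf(G;F)$ for every graph and every field. The entries of a matrix $\Gamma$ in the definition of $\Hf$ generate a finitely generated ring. Reduction modulo a maximal ideal gives such a matrix over a finite field, and the rank does not increase. Over that field, $x\mapsto\Gamma x$ is an index code of rate $\rk\Gamma/d$.

Apply Theorem~\ref{main:transfer} to the set $N$ of Section~\ref{sec:terms}, with $w_Z=1$, all other weights equal to $100$, and
\[
 \Lambda(h)=181\eps(h)-h(Y).
\]
The inequality of Proposition~\ref{prop:upper} is linear and homogeneous. Averaging over the values of the conditioning variable shows that it holds for every entropy function. Hence $\Lambda(h)\ge-\theta_\kappa$ whenever $h(Z)\le1$. Over every field, the rank functions of Proposition~\ref{prop:model} satisfy $\Lambda(\rho)/d\to-\theta_\kappa$. It follows that
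\[
 a-\frac{\theta_\kappa}{q}\le\beta(G)\le\Hf(G;F)\le a-\frac{\theta_\kappa}{q}.
\]
Lemma~\ref{lem:walks} gives the two assertions, for $\kappa=\{0,1,2\}$ and $\kappa=\{1,2\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:cor}]
Take the first graph of Theorem~\ref{main}. Every quotient $\rk\Gamma/d$ is rational, so none equals $\Hf(G;F)$. For the guessing number we use the identity $\gn(G)=|V|-\beta(G)$ \cite{Maz}, whose proof is short. Every fiber of an index code is admissible in the definition of $\gn$, and a largest fiber gives $\gn(G)\ge|V|-\beta(G)$. Conversely, let $\m C$ be admissible and identify $\Sigma$ with a cyclic group. A random choice shows that $O(t)\,(|\Sigma|^{|V|}/|\mathcal C|)^t$ translates of $\mathcal C^t$ cover $(\Sigma^t)^V$. Broadcasting the index of a translate that contains $x$ is an index code. Letting $t\to\infty$ gives the reverse inequality.
\end{proof}

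The usual lower bounds for the broadcast rate are values of linear programs with rational data \cite{BKL,BCDRV}. For the graphs of Theorem~\ref{main}, every such bound is strict. This remains so after adding any finite number of copy steps or of information inequalities with rational coefficients.

\end{document}
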